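# The Wong–Zakai limit for fractional Brownian motion with Hurst index $H\le 1/4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study differential equations driven by smoothed fractional Brownian motion with $0<H\le 1/4$, without rescaling the noise or modifying its iterated integrals. We identify the limit for every left-invariant equation on a Lie group, hence for every linear system, and for every driftless volume-preserving analytic system on a compact manifold. Either the solution escapes to infinity, or it equidistributes instantly along the derived Lie algebra and follows a Doss–Sussmann flow transversally. The limit is measure-valued and does not depend on the approximation. Both results follow from an averaging theorem for unitary evolutions. For $H<1/4$ it gives a hierarchy of relaxation times $\varepsilon^{(1-4H)(1-2H)^m}$, $m\ge0$, all of which we prove to be sharp.

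## 1. Introduction

Let $B$ be a two-sided $d$-dimensional fractional Brownian motion (fBm) with Hurst index $H$, and let $B^\varepsilon$ be a regularisation at scale $\varepsilon$. We ask what happens as $\varepsilon\to0$ to the solution of

$$\dot Y^\varepsilon_t=V_0(Y_t^\varepsilon)+\sum_{i=1}^d V_i(Y^\varepsilon_t)\,\dot B^{\varepsilon,i}_t .\tag{1}$$

### 1.1 Previous results

If $V_1,\dots,V_d$ commute, $Y^\varepsilon$ converges for every $H$ [Do, Su]. For general fields, Coutin and Qian [CQ] proved convergence when $H>1/4$. They also showed that the Lévy area fails to converge when $H\le1/4$. Tindel and Unterberger [TU] raised the question whether a coherent theory nevertheless exists below this threshold, and built one for a complex analytic variant of fBm. For real fBm with $H\le 1/4$, three kinds of results are known.

* **Non-canonical lifts exist** [LV, U1, NT]. Xu [Xu] constructs stationary, causal, self-similar ones. They are not limits of the standard approximations.
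* **No lift is local.** Chevyrev and Ferrucci [CF] proved this for square-integrable lifts, and Han [Han] removed the moment assumption.
* **Weakened noise gives a diffusion.** Hairer [Ha] multiplies $B^\varepsilon$ by $\varepsilon^{1/4-H}$, or by a vanishing logarithmic factor if $H=1/4$. He obtains a diffusion along the brackets $[V_i,V_j]$, extending a central limit theorem for the area [U2]. For $H<1/4$, by self-similarity, this describes (1) over times of order $\varepsilon^{1-4H}$.

To our knowledge, the limit of (1) itself over times of order one has not been identified for a general class of non-commuting fields. That is the subject of this paper.

### 1.2 The limits

From now on $0<H\le1/4$. We allow any approximation $x^\varepsilon_t=\int x\,d\mu_t^\varepsilon$, where $\mu^\varepsilon_t$ is a signed measure of mass one on $[t-\varepsilon,t+\varepsilon]$ and, for a fixed $K$,

$$\|\mu_t^\varepsilon\|_{TV}\le K,\qquad \|\mu_t^\varepsilon-\mu_s^\varepsilon\|_{TV}\le K|t-s|/\varepsilon .\tag{2}$$

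This includes compactly supported mollifiers and the *polygonal* approximation, that is, linear interpolation on $\varepsilon\mathbb Z$.

Write $y\cdot V=\sum_{i=1}^d y^iV_i$. Let $\mathfrak g'$ be the span of all iterated brackets of $V_1,\dots,V_d$ of length at least two. For random probability measures $\nu_t$, write $Y^\varepsilon\rightsquigarrow\nu$ if

$$\int_0^SF(Y^\varepsilon_t)\,dt\longrightarrow\int_0^S\nu_t(F)\,dt\quad\text{in probability}$$

for all $S\in[0,1]$ and all continuous compactly supported $F$.

**Theorem 1 (Lie groups).** *Let $V_0,\dots,V_d$ be left-invariant fields on a Lie group $G$, and let $Y_0^\varepsilon=e$. Let $G'$ be the closure of the subgroup generated by $\exp\mathfrak g'$.*

*(a) If $G'$ is not compact, then $\mathbb E\int_0^1\mathbf 1_C(Y^\varepsilon_t)\,dt\to0$ for every compact $C\subset G$.*

*(b) Suppose that $G'$ is compact. Let $\tilde G$ be its normaliser and put $\bar V_0=\int_{G'}\mathrm{Ad}_gV_0\,dg$. In the Lie group $\tilde G/G'$ define*

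$$z_t=k_t\exp(B_t\cdot V),\qquad \dot k_t=k_t\,\mathrm{Ad}_{\exp(B_t\cdot V)}\bar V_0,\qquad k_0=e .$$

*Then $Y_t^\varepsilon G'\to z_t$ in $G/G'$, uniformly on $[0,1]$ in probability. Moreover $Y^\varepsilon\rightsquigarrow\nu$, where $\nu_t$ is the Haar probability measure on the coset $z_t$.*

For $G=GL_p(\mathbb R)$ this covers all linear systems. The determinant converges, so in case (a) the norm of the fundamental solution tends to infinity in measure.

**Theorem 2 (manifolds).** *Let $V_0,\dots,V_d$ be smooth fields on a compact connected manifold $M$. Let $Y_0$ be independent of $B$, with a smooth positive law $\mathsf m$.*

*(a) If along some sequence $\varepsilon\to0$ the flows of (1) converge in $\mathrm{Diff}^1(M)$, in measure on $\Omega\times[0,1]$, then $V_1,\dots,V_d$ commute.*

*(b) Suppose that $V_0=0$ and that the $V_i$ are real-analytic and preserve $\mathsf m$. Let $(\mathsf m_x)$ be the disintegration of $\mathsf m$ over the $\sigma$-field of sets invariant, modulo null sets, under the flows of $\mathfrak g'$. Then*

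$$Y^\varepsilon\rightsquigarrow\nu,\qquad \nu_t=\mathsf m_{\exp(B_t\cdot V)Y_0}.$$

*(c) Suppose that $\mathfrak g'$ spans every tangent space, with $V_0$ arbitrary. If $V_1,\dots,V_d$ preserve $\mathsf m$, then $Y^\varepsilon\rightsquigarrow\nu$ with $\nu_t=\mathsf m$. If they preserve no common smooth positive measure, the Jacobian of the flow tends to $0$ in measure on $\Omega\times[0,1]\times M$.*

For the polygonal approximation no time average is needed.

**Theorem 3 (fixed times).** *Let $V_0=0$, use the polygonal approximation, and let $0<t_1<\dots<t_n$.*

*(a) In Theorem 1(a), $Y^\varepsilon_{t_1}\to\infty$ in probability.*

*(b) In Theorem 2(b), and in the first case of Theorem 2(c), $(B,Y_0,Y^\varepsilon_{t_1},\dots,Y^\varepsilon_{t_n})$ converges in law to $(B,Y_0,Z_1,\dots,Z_n)$. Given $(B,Y_0)$, the $Z_j$ are independent with laws $\nu_{t_j}$.*

*(c) Let $\Sigma$ be a compact connected $d$-dimensional Riemannian manifold with everywhere nondegenerate Ricci tensor. Develop $B^\varepsilon$ onto $\Sigma$ by Cartan's rolling map, starting from an independent uniform frame. The positions at times $t_1,\dots,t_n$ converge in law to independent uniform points of $\Sigma$.*

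### 1.3 The averaging theorem

A *unitary system* consists of a real separable Hilbert space $\mathcal H$, a dense subspace $\mathcal D$, skew-symmetric maps $A_0,\dots,A_d:\mathcal D\to\mathcal D$, and unitary operators $T_{s,t}$, $s\le t$, attached to each locally Lipschitz path $x$. The $T_{s,t}$ are strongly continuous in $(s,t)$ and are measurable functions of the increments of $x$ on $[s,t]$. They satisfy

$$T_{s,u}T_{u,t}=T_{s,t},\qquad T_{s,t}\phi=\phi+\int_s^tT_{s,u}(A_0+\dot x_u\cdot A)\phi\,du\quad(\phi\in\mathcal D).\tag{3}$$

Unless stated otherwise, $x=B^\varepsilon$. For a word $w=i_1\cdots i_q$ in the letters $1,\dots,d$, put $A_w=A_{i_1}\cdots A_{i_q}$. Define $\mathcal D_{-1}=\{0\}$ and

$$\mathcal D_m=\operatorname{span}\{A_w[A_i,A_j]\phi:\ |w|\le m,\ 1\le i,j\le d,\ \phi\in\mathcal D\},\qquad \mathcal K=\Big(\bigcup_m\mathcal D_m\Big)^\perp .$$

Let $\tau_0=\varepsilon^{1-4H}$ if $H<1/4$, and $\tau_0=1/|\log\varepsilon|$ if $H=1/4$. Put

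$$\tau_{m+1}=\tau_m^{\,1-2H}.$$

**Theorem 4.** *(a) For every unitary system and every $f\in\mathcal D_m$ there is $C$ such that, for all small $\varepsilon$ and all $S\in[0,1]$,*

$$\mathbb E\Big\|\int_0^ST_{0,t}f\,dt\Big\|^2\le C\,S\,\tau_m .\tag{4}$$

*Consequently the left side tends to $0$ for every $f\perp\mathcal K$.*

*(b) Suppose that $H<1/4$, $\dim\mathcal H<\infty$, $A_0=0$, and the approximation is polygonal. If $f\perp\mathcal D_{m-1}$, then*

$$\mathbb E\|T_{0,t}f-f\|^2\le C\big(t/\tau_m+\tau_m^{2H}\big).$$

*Hence for nonzero $f\in\mathcal D_m\cap\mathcal D_{m-1}^\perp$, the bound (4) is attained up to a constant at $S=c\tau_m$, with $c>0$ small.*

Every $m$ occurs in (b). In $\mathbb R^p$ let $L_{ab}=e_ae_b^{\mathsf T}-e_be_a^{\mathsf T}$, $A_1=\sum_aL_{a,a+1}$ and $A_2=L_{12}$. Then $\mathcal D_0=\operatorname{span}(e_1,e_3)$, and $\mathcal D_m=\operatorname{span}(e_1,\dots,e_{m+3})$ for $1\le m\le p-3$.

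For $H<1/4$, the scale $\tau_0$ is that of [Ha]. The scales $\tau_m$, $m\ge1$, appear to be new. The exponent $1-2H$ also arises when fBm with $H>1/3$ is homogenised against an independent fast variable [HL].

**Idea of the proof.** Unitarity bounds the total influence of small bumps of noise placed in disjoint time windows. A pair of bumps produces a commutator. When $H\le1/4$, the bound forces commutators to average to zero. Single bumps at all scales show that $A_i$ acts like a Malliavin derivative. This carries the estimate from $\mathcal D_m$ to $\mathcal D_{m+1}$, even for long brackets whose direct effect at scale $\varepsilon$ is negligible.

**Scope.** We do not identify the one-point limit in the volume-collapsing case of Theorem 2(c), and we do not prove sharpness at $H=1/4$. Condition (2) excludes kernels of unbounded support, such as the Poisson kernel underlying [TU].

## 2. Gaussian preliminaries

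We identify paths that differ by a constant. If $h'\in C_c^\infty(\mathbb R;\mathbb R^d)$, then $h$ belongs to the Cameron–Martin space $\mathfrak H=\dot H^{H+1/2}$ of $B$, and

$$\|h\|_{\mathfrak H}^2=c_H\iint\frac{|h(s)-h(t)|^2}{|s-t|^{2+2H}}\,ds\,dt .$$

Thus $\|h(\cdot/\ell)\|_{\mathfrak H}=\ell^{-H}\|h\|_{\mathfrak H}$. If the functions $h_k$ have disjoint supports, then for each $(s,t)$ at most two of the differences $h_k(s)-h_k(t)$ are nonzero. Hence

$$\Big\|\sum_k h_k\Big\|_{\mathfrak H}^2\le2\sum_k\|h_k\|_{\mathfrak H}^2.\tag{5}$$

Call a finite family $(e_a)$ *Bessel* if $\|\sum c_ae_a\|_{\mathfrak H}^2\le\sum c_a^2$ for all real $c_a$.

For a scalar or $\mathcal H$-valued chaos series $F=\sum F_k$ and $0<\rho\le1$, put

$$\|F\|_\rho^2=\sum_k\rho^{2k}\|F_k\|_{L^2}^2,\qquad \rho_0=1/\sqrt2 .$$

The Malliavin derivative $D_h$ is defined term by term on such series, so no differentiability of $F$ is required. If $F$ is bounded and invariant under translation by $\mathbb Rh$, and $X$ lies in a finite sum of chaoses, then $D_h(XF)=(D_hX)F$.

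**Lemma 5.** *Let $0<\rho<\rho'\le1$.*

1. $\|D_hF\|_\rho\le C\|h\|_{\mathfrak H}\|F\|_{\rho'}$.
2. *For scalar $F\in L^2$, $\ \|F\|_{\rho_0}\le\|F\|_{L^{3/2}}$.*
3. *For bounded scalar $F$ and scalar $X$ in the chaoses of order at most $n$, $\ \|XF\|_\rho\le C\|X\|_{L^2}\|F\|_{\rho'}$.*

*The constants depend only on $\rho,\rho',n$.*

*Proof.* Part 1 follows from $\|D_hF_k\|_{L^2}\le\sqrt k\|h\|_{\mathfrak H}\|F_k\|_{L^2}$. Part 2 is Nelson's hypercontractive inequality [Ja, Ch. 5]. For part 3, choose $p>2$ with $\rho\sqrt{p-1}<\rho'$. Hölder's inequality and hypercontractivity give

$$\|XF_k\|_{L^2}\le C(p-1)^{k/2}\|X\|_{L^2}\|F_k\|_{L^2}.$$

The product $XF_k$ has no chaos of order below $k-n$, so $\|XF_k\|_\rho\le\rho^{k-n}\|XF_k\|_{L^2}$. Sum over $k$. ∎

Finally, (2) gives, for $p<\infty$ and Lipschitz $h$,

$$\Big\|\int_s^t|\dot B_u^\varepsilon|\,du\Big\|_{L^p}\le C_p(t-s)\varepsilon^{H-1},\qquad |h^\varepsilon-h|\le K\varepsilon\|h'\|_\infty,\qquad|\dot h^\varepsilon|\le4K\|h'\|_\infty .\tag{6}$$

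## 3. Proof of Theorem 4(a)

Fix $f$ and $S\in(0,1]$, and put $\theta_m=\tau_m^{1/2}$. Constants never depend on $\varepsilon$ or $S$. Define

$$r_{s,t}=\int_{[s,t]\cap[0,S]}T_{u,t}^*f\,du,\qquad \psi_t=r_{-\infty,t},\qquad N=\sup_t\|\psi_t\|_{L^2(\Omega;\mathcal H)}+\sqrt S\,\theta_0 .$$

Then $\psi_t=0$ for $t\le0$, and

$$\psi_t=T_{s,t}^*\psi_s+r_{s,t}\quad(s\le t),\qquad T_{0,t}\psi_t=\int_0^{t\wedge S}T_{0,u}f\,du\quad(t\ge0).\tag{7}$$

We must show that $N\le C\sqrt S\,\theta_m$ when $f\in\mathcal D_m$.

### 3.1 The influence bound

**Lemma 6.** *Let $\ell\ge4\varepsilon$. Let $(e_a)$ be a Bessel family of smooth functions supported in $[-3\ell/4,-\ell/4]$, and let $D_{a,t}$ be the derivative in the direction $e_a(\cdot-t)$. Then*

$$\int_0^\infty\Big(\sum_a\|D_{a,t}\psi_t\|_{\rho_0}^2+\sum_{a<b}\|D_{a,t}D_{b,t}\psi_t\|_{\rho_0}^2\Big)dt\le16\,\ell N^2 .$$

*Proof.* Fix $u\in(0,\ell]$ and $n\geq0$. For $0\le k\le n$ put $t_k=u+k\ell$ and $e_{k,a}=e_a(\cdot-t_k)$. Take independent standard Gaussians $\xi_{k,a}$, and let $\Xi=\frac12\sum_{k,a}\xi_{k,a}e_{k,a}$.

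By (5) and duality, the covariance of $\Xi$ is at most half that of $B$, as quadratic forms on linear combinations of increments. We may therefore realise

$$B=\rho_0B'+Z+\Xi,$$

where $B'$ is an fBm, $Z$ is a continuous centred Gaussian process, and $B',Z,\xi$ are independent. Gaussian integration by parts and Mehler's formula give, for $a\ne b$,

$$\begin{aligned}
\big\|\mathbb E[\xi_{k,a}F(B)\mid B']\big\|_{L^2}&=\tfrac12\|D_{a,t_k}F\|_{\rho_0},\\
\big\|\mathbb E[\xi_{k,a}\xi_{k,b}F(B)\mid B']\big\|_{L^2}&=\tfrac14\|D_{a,t_k}D_{b,t_k}F\|_{\rho_0}.
\end{aligned}\tag{8}$$

These identities hold first for polynomial $F$. They extend to $F\in L^2$ by Lemma 5.

The function $e_{k,a}^\varepsilon$ vanishes outside $(t_k-\ell,t_k)$. Write $\xi_k=(\xi_{k,a})_a$. Then $\psi_{t_k}$ depends only on $B',Z,\xi_0,\dots,\xi_k$. Put $\mathcal G_k=\sigma(B',Z,\xi_k,\dots,\xi_n)$. Both $T_{t_k,t_n}$ and $r_{t_k,t_n}$ are $\mathcal G_{k+1}$-measurable, so (7) gives

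$$\mathbb E[\psi_{t_n}\mid\mathcal G_k]-\mathbb E[\psi_{t_n}\mid\mathcal G_{k+1}]=T^*_{t_k,t_n}\Delta_k,$$

where

$$\Delta_k=\mathbb E[\psi_{t_k}\mid B',Z,\xi_k]-\mathbb E[\psi_{t_k}\mid B',Z].$$

Martingale differences are orthogonal and $T_{t_k,t_n}$ is unitary. Hence $\sum_k\mathbb E\|\Delta_k\|^2\le N^2$.

Let $\zeta$ range over the variables $\xi_{k,a}$ and $\xi_{k,a}\xi_{k,b}$, $a<b$. They are centred, orthonormal and independent of $(B',Z)$. The inequalities of Bessel and Jensen give

$$\sum_\zeta\big\|\mathbb E[\zeta\psi_{t_k}\mid B']\big\|_{L^2}^2=\sum_\zeta\big\|\mathbb E[\zeta\Delta_k\mid B']\big\|_{L^2}^2\le\mathbb E\|\Delta_k\|^2 .$$

Apply (8), sum over $k$, let $n\to\infty$, and integrate over $u$. ∎

### 3.2 Expansion on a short window

For a process $F_t$ put $|F|_\rho^2=\int_0^\infty e^{-t}\|F_t\|_\rho^2\,dt$. For $\phi\in\mathcal D$ put

$$u^\phi_t=\langle\psi_t,\phi\rangle,\qquad[\phi]_\rho=|u^\phi|_\rho .$$

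Note that $|u^\phi_{\cdot-\ell}|_\rho=e^{-\ell/2}[\phi]_\rho$. Given $\beta=\beta(\varepsilon)$, write $\mathcal D_m\preceq\beta$ if, for every $\phi\in\mathcal D_m$ and every $\rho<\rho_0$,

$$[\phi]_\rho\le C_{\phi,\rho}\,N\beta\quad\text{for all small }\varepsilon .$$

Trivially $\mathcal D_m\preceq1$. Our aim is $\mathcal D_m\preceq\theta_m$.

Fix $n=\lceil2/H\rceil$. Suppose $4\varepsilon\le\ell\le\varepsilon^{1-H/2}$ and set $\Lambda=\ell\varepsilon^{H-1}$, so that $\Lambda^{n+1}\le\varepsilon$. Let $X_t^w$ be the iterated integral of $B^\varepsilon$ on $[t-\ell,t]$ associated with the word $w$. It lies in the chaoses of order at most $|w|$, and $\|X^w_t\|_{L^2}\le C\Lambda^{|w|}$ by (6).

Iterate (3) in the noise terms only. This gives

$$T_{t-\ell,t}\phi=\sum_{|w|\le n}X_t^wA_w\phi+E_t,\qquad\|E_t\|\le C_\phi\big(\lambda^{n+1}+\ell(1+\lambda)^n\big),$$

where $\lambda=\int_{t-\ell}^t|\dot B^\varepsilon|$. Hence $\|E_t\|_{L^6}\le C\ell$. By (7),

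$$u_t^\phi=\sum_{|w|\le n}X^w_t\,u^{A_w\phi}_{t-\ell}+R_t,\qquad R_t=\langle\psi_{t-\ell},E_t\rangle+\langle r_{t-\ell,t},\phi\rangle .\tag{9}$$

The first term of $R_t$ has $L^{3/2}$ norm at most $CN\ell$. Also $\int\|r_{t-\ell,t}\|^2dt\le\ell^2S\|f\|^2$. Since $\sqrt S\le N/\theta_0$, Lemma 5(2) yields

$$|R|_{\rho_0}\le CN\ell/\theta_0 .\tag{10}$$

### 3.3 Two inequalities

**Lemma 7.** *Suppose that $\mathcal D_m\preceq\beta_m$ for all $m$.*

*(i) If $H=1/4$, then $\mathcal D_0\preceq\theta_0$. If $H<1/4$, then*

$$\mathcal D_0\preceq\theta_0+\sum_{q=1}^n\varepsilon^{qH}\beta_q.$$

*(ii) For any choice of $\tau=\tau(\varepsilon)\in[4\varepsilon,1]$,*

$$\mathcal D_{m+1}\preceq\tau^{-H}\beta_m+\tau^{1/2-H}+\sum_{q=1}^n\varepsilon^{qH}\beta_{m+1+q}.$$

*Proof of (i).* Fix $i\ne j$ and $\phi\in\mathcal D$. Let $\bar\nu=1$ if $H<1/4$, and $\bar\nu=\lfloor\varepsilon^{-1/20}\rfloor$ if $H=1/4$. Put $\ell=L\bar\nu\varepsilon$, with $L$ a large constant. Take a nonzero $\eta\in C_c^\infty(-3/4,-1/4)$. For $1\le\nu\le\bar\nu$ define

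$$\begin{aligned}
h_\nu(s)&=\kappa\,\ell^H\nu^{-H-1/2}\eta(s/\ell)\cos(2\pi\nu s/\ell)\,\mathbf e_i,\\
k_\nu(s)&=\kappa\,\ell^H\nu^{-H-1/2}\eta(s/\ell)\sin(2\pi\nu s/\ell)\,\mathbf e_j ,
\end{aligned}$$

where $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis. (Similar packets are used in [Han].) Multiplication by $\eta$ is bounded from $H^\sigma(\mathbb R/\mathbb Z)$ to $H^\sigma(\mathbb R)$ for $\sigma=0,1$, and hence for $\sigma=H+1/2$. So these $2\bar\nu$ functions form a Bessel family, for a constant $\kappa>0$ independent of $\bar\nu$ and $\ell$.

Let $\partial_\nu$ denote the second derivative in the directions $h_\nu(\cdot-t)$ and $k_\nu(\cdot-t)$. Translation in these directions changes neither $\psi_{t-\ell}$ nor the increments $X_t^1,\dots,X_t^d$. We apply $\partial_\nu$ to (9).

Among the words of length two, only $ij$ and $ji$ contribute. They give $a_\nu(t)\,u^{[A_i,A_j]\phi}_{t-\ell}$, where $a_\nu(t)$ is the signed area of the smoothed loop $((h_\nu+k_\nu)(\cdot-t))^\varepsilon$. Without smoothing, this area equals $\pi\kappa^2(\ell/\nu)^{2H}\int\eta^2$. For compactly supported scalar functions $h,k$,

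$$\int h^\varepsilon dk^\varepsilon-\int h\,dk=\int(h^\varepsilon-h)\,dk^\varepsilon-\int(k^\varepsilon-k)\,dh .$$

So by (6), smoothing causes a relative error $O(\nu\varepsilon/\ell)=O(1/L)$. Fix $L$ so large that $a_\nu(t)\ge c(\ell/\nu)^{2H}$.

For longer words, let $A_w^{\rm sym}$ be the average of $A_w$ over permutations of its letters. The shuffle identity gives

$$\sum_{|w|=q}X^w_tA_w^{\rm sym}=\frac1{q!}\Big(\sum_{a=1}^dX^a_tA_a\Big)^q,$$

and this expression is invariant under our translations. We may therefore replace $A_w\phi$ by $\phi_w=(A_w-A_w^{\rm sym})\phi$. Writing permutations as products of adjacent transpositions shows that $\phi_w\in\mathcal D_{|w|-2}$. Thus

$$\partial_\nu u_t^\phi=a_\nu(t)\,u_{t-\ell}^{[A_i,A_j]\phi}+\sum_{3\le|w|\le n}(\partial_\nu X^w_t)\,u_{t-\ell}^{\phi_w}+\partial_\nu R_t .$$

Take the norm $|\cdot|_\rho$, and then the $\ell^2$ norm in $\nu$. Lemma 6 controls the left side. Lemma 5 and (10) control the last two terms. We obtain

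$$\ell^{2H}\Big(\sum_{\nu\le\bar\nu}\nu^{-4H}\Big)^{1/2}\big[[A_i,A_j]\phi\big]_\rho\le CN\Big(\ell^{1/2}+\frac{\bar\nu^{1/2}\ell}{\theta_0}+\bar\nu^{1/2}\sum_{q=1}^n\Lambda^{q+2}\beta_q\Big).$$

In both cases $\bar\nu\ell\le C\theta_0^2$, so the second term on the right is absorbed by the first. For $H<1/4$ this is the claim.

For $H=1/4$, use the trivial bounds $\beta_q=1$. Then $\bar\nu^{1/2}\Lambda^3\ell^{-1/2}\le C\bar\nu^3\varepsilon^{1/4}\le C$, while $\sum_{\nu\le\bar\nu}\nu^{-1}\ge c|\log\varepsilon|$. This proves (i).

*Proof of (ii).* We have $\mathcal D_{m+1}=\mathcal D_m+\sum_iA_i\mathcal D_m$. It therefore suffices to bound $[A_i\phi]_\rho$ for $\phi\in\mathcal D_m$.

Let $\chi$ be smooth, equal to $0$ on $(-\infty,-3/4]$ and to $1$ on $[-1/2,\infty)$. Put $\ell_k=2^{k+2}\varepsilon$, and choose $k_*$ with $\ell_{k_*}\le\tau<2\ell_{k_*}$. Let $D^k$ be the derivative in the direction $\chi((\cdot-t)/\ell_k)\,\mathbf e_i$, which has norm $c\ell_k^{-H}$.

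Apply $D^0$ to (9), with $\ell=\ell_0$. Translation in this direction fixes $\psi_{t-\ell}$ and shifts the increment of $B^\varepsilon$ over $[t-\ell,t]$ by $\mathbf e_i$. Hence

$$D^0u_t^\phi=u_{t-\ell}^{A_i\phi}+\sum_{2\le|w|\le n}(D^0X_t^w)\,u_{t-\ell}^{A_w\phi}+D^0R_t .$$

Here $A_w\phi\in\mathcal D_{m+|w|}$ and $\|D^0X^w_t\|_{L^2}\le C\varepsilon^{(|w|-1)H}$. Since $\theta_0\ge\varepsilon^{1/2}$, (10) gives $|D^0R|_\rho\le CN\varepsilon^{1/2-H}$. By Lemma 5,

$$[A_i\phi]_\rho\le C|D^0u^\phi|_\rho+CN\Big(\varepsilon^{1/2-H}+\sum_{q=1}^n\varepsilon^{qH}\beta_{m+1+q}\Big).$$

Now write

$$D^0=D^{k_*}-\sum_{k=1}^{k_*}(D^k-D^{k-1}).$$

For $\rho<\rho'<\rho_0$, Lemma 5 gives

$$|D^{k_*}u^\phi|_\rho\le C\tau^{-H}[\phi]_{\rho'}\le CN\tau^{-H}\beta_m.$$

The direction of $D^k-D^{k-1}$ is a bump supported in $[t-3\ell_k/4,t-\ell_k/4]$, of norm $c\ell_k^{-H}$. Lemma 6 therefore gives

$$|(D^k-D^{k-1})u^\phi|_\rho\le CN\ell_k^{1/2-H}.$$

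These terms sum to at most $CN\tau^{1/2-H}$. ∎

### 3.4 Conclusion

We apply Lemma 7(ii) with $\tau=\tau_m$, for which

$$\tau_m^{-H}\theta_m=\tau_m^{1/2-H}=\theta_{m+1}.$$

If $H=1/4$, induction on $m$ gives $\mathcal D_m\preceq\theta_m$. Indeed, we may use the trivial bound for the higher indices, because $\varepsilon^H\le\theta_{m+1}$.

If $H<1/4$, then $\varepsilon^H\theta_{m+1}/\theta_m\le\varepsilon^H\theta_0^{-2H}=\varepsilon^{4H^2}$. Hence

$$\varepsilon^{qH}\theta_{m+q}\le\varepsilon^{4H^2}\theta_m\qquad(q\ge1).$$

Suppose that $\mathcal D_m\preceq\varepsilon^{-a}\theta_m$ for all $m$. This holds trivially for $a=1/2$. Put $a'=\max(a-4H^2,0)$. Lemma 7(i) gives $\mathcal D_0\preceq\varepsilon^{-a'}\theta_0$. Lemma 7(ii) and induction on $m$ then give $\mathcal D_m\preceq\varepsilon^{-a'}\theta_m$ for all $m$. After finitely many repetitions we reach $a=0$.

Finally let $f\in\mathcal D_m$. By (7), $\frac d{dt}\|\psi_t\|^2=2u_t^f$ on $(0,S)$, and $\|\psi_t\|$ is constant afterwards. Since $|\mathbb Eu_t^f|\le\|u_t^f\|_\rho$,

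$$\sup_t\mathbb E\|\psi_t\|^2\le C\sqrt S\,[f]_\rho\le C\sqrt S\,\theta_mN .$$

Thus $N^2\le C\sqrt S\,\theta_mN+2S\theta_0^2$, and so $N\le C\sqrt S\,\theta_m$. (This closing step is in the spirit of the $H_{-1}$ bound of [KV].) This proves (4). The assertion for $f\perp\mathcal K$ follows by density. ∎

## 4. Identification of the limits

Let $\mathsf m$ be a smooth positive measure on $M$, or a right Haar measure on $G$. Let $\Phi_{s,t}$ be the flow of (1), and let $J_{s,t}$ be its Jacobian with respect to $\mathsf m$. Then

$$\mathcal H=L^2(\mathsf m),\quad\mathcal D=C_c^\infty,\quad T_{s,t}f=J_{s,t}^{1/2}\,f\circ\Phi_{s,t},\quad A_V=V+\tfrac12\operatorname{div}V$$

define a unitary system, with $A_i=A_{V_i}$. Since $A_VA_W\phi=A_{[V,W]}\phi+A_WA_V\phi$,

$$\mathcal K=\{\psi\in L^2:\ A_W\psi=0\text{ as a distribution, for all }W\in\mathfrak g'\}.$$

Let $P$ be the orthogonal projection onto $\mathcal K$. If $V_1,\dots,V_d$ preserve $\mathsf m$, then $\mathcal K$ consists of the functions invariant under the flows of $\mathfrak g'$.

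### Proof of Theorem 1

Here $T_{0,t}=R_{Y_t^\varepsilon}$, where $R$ is the right regular representation. The space $\mathcal K$ consists of the $G'$-invariant vectors.

(a) Matrix coefficients of $R$ vanish at infinity, so $\mathcal K=\{0\}$. Choose nonnegative $\psi,f\in C_c(G)$ with $\langle\psi,R_gf\rangle\ge\mathbf 1_C(g)$, and apply Theorem 4(a).

(b) Now $P=\int_{G'}R_g\,dg$. Put $\bar F(x)=\int_{G'}F(xg)\,dg$. For $F(x)=\langle\psi,R_xf\rangle$, Theorem 4(a) applied to $f-Pf$ gives

$$\int_0^S(F-\bar F)(Y_t^\varepsilon)\,dt\to0\quad\text{in }L^2.\tag{11}$$

Such $F$ are dense in $C_0(G)$, so (11) holds for all $F\in C_0(G)$. It holds for every choice of drift. It remains to prove that $Y^\varepsilon G'\to z$.

Let $\tilde Y^\varepsilon$ solve (1) with $\bar V_0$ in place of $V_0$. The elements $\exp(sV_i)$, $i\ge1$, normalise $G'$, and $\exp(s\bar V_0)$ centralises it. So $\tilde Y^\varepsilon$ stays in $\tilde G$.

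In $\tilde G/G'$ the images of $V_1,\dots,V_d$ commute. Hence $\tilde Y^\varepsilon G'$ is given by the formula for $z$, with $B^\varepsilon-B_0^\varepsilon$ in place of $B$. It converges uniformly to $z$. In particular, the paths $\tilde Y^\varepsilon$ stay in a random compact set independent of $\varepsilon$.

The process $q^\varepsilon=Y^\varepsilon(\tilde Y^\varepsilon)^{-1}$ solves

$$\dot q^\varepsilon=q^\varepsilon b^\varepsilon,\qquad b_t^\varepsilon=\mathrm{Ad}_{\tilde Y_t^\varepsilon}(V_0-\bar V_0).$$

The function $F(x)=\mathrm{Ad}_x(V_0-\bar V_0)$ has $\bar F=0$. Multiply it by a right $G'$-invariant cutoff and apply (11) to $\tilde Y^\varepsilon$. This gives $\int_0^Sb_t^\varepsilon\,dt\to0$ in probability for each $S$.

Every sequence $\varepsilon\to0$ therefore has a subsequence along which, almost surely, $b^\varepsilon$ is bounded and tends weakly to $0$. By Arzelà–Ascoli and passage to the limit in the integral equation, $q^\varepsilon\to e$ uniformly. Thus $Y^\varepsilon G'\to z$ in probability. ∎

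### Proof of Theorem 2

(a) Under the assumption, $T_{0,t}$ converges strongly, in measure, to unitary operators $U_t$. For $f=[A_i,A_j]\phi$, Theorem 4(a) gives $\int_0^SU_tf\,dt=0$ almost surely for all rational $S$. Hence $U_tf=0$ almost everywhere, so $f=0$. As $\phi$ is arbitrary, $[V_i,V_j]=0$.

(b) Here $PF(x)=\mathsf m_x(F)$. We claim that for every driving path $x$,

$$e^{y\cdot A}\mathcal K=\mathcal K\quad(y\in\mathbb R^d),\qquad T_{s,t}P=e^{(x_t-x_s)\cdot A}P .\tag{12}$$

Let $\psi\in\mathcal K$, $W\in\mathfrak g'$ and $\phi\in\mathcal D$. Let $W_r$ be the pull-back of $W$ by $\exp(r\,y\cdot V)$. It is jointly analytic in $r$ and the space variable. So $r\mapsto\langle\psi,W_r\phi\rangle$ is analytic on $\mathbb R$. Its derivatives at $0$ are $\langle\psi,(\mathrm{ad}_{y\cdot V}^kW)\phi\rangle=0$, so it vanishes identically. Since $W_1=e^{y\cdot A}We^{-y\cdot A}$, we get $e^{-y\cdot A}\psi\in\mathcal K$. This proves the first claim.

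It follows that $P$ commutes with $e^{y\cdot A}$. Hence

$$\frac d{dr}Pe^{-ry\cdot A}A_ie^{ry\cdot A}\phi=e^{-ry\cdot A}P[A_i,y\cdot A]e^{ry\cdot A}\phi=0.$$

Duhamel's formula now gives $\partial_{y^i}Pe^{y\cdot A}\phi=Pe^{y\cdot A}A_i\phi$. Therefore $u\mapsto Pe^{(x_u-x_s)\cdot A}T_{u,t}\phi$ is constant, and $PT_{s,t}=Pe^{(x_t-x_s)\cdot A}$. Taking adjoints shows that $T_{s,t}^*$ maps $\mathcal K$ onto itself and agrees there with $e^{-(x_t-x_s)\cdot A}$. This proves (12).

Now write $F=PF+(1-P)F$. Apply (12) to the first term and Theorem 4(a) to the second.

(c) Let $\psi\in\mathcal K$. Choosing a local frame in $\mathfrak g'$, we find that $d\psi=\psi\,\omega$ locally, for a smooth one-form $\omega$. So $\psi$ is smooth, and it either vanishes identically or vanishes nowhere. Hence $\dim\mathcal K\le1$.

Suppose $\mathcal K=\mathbb R\psi$ with $\psi\neq0$. For $i\ge1$, the function $A_i\psi$ lies in $\mathcal K$, because $A_i\mathcal D_m\subset\mathcal D_{m+1}$. It is also orthogonal to $\psi$, so it vanishes. Thus $V_1,\dots,V_d$ preserve $\psi^2\mathsf m$.

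If they preserve no smooth positive measure, it follows that $\mathcal K=\{0\}$. Then

$$\mathbb E\int_0^1\!\!\int_MJ_{0,t}^{1/2}\,d\mathsf m\,dt=\mathbb E\Big\langle1,\int_0^1T_{0,t}1\,dt\Big\rangle\to0 .$$

If they preserve $\mathsf m$, then $\mathcal K=\mathbb R1$. Since $A_01\perp1$,

$$J_{0,t}^{1/2}-1=\int_0^tT_{0,s}A_01\,ds\to0\quad\text{in }L^2(\Omega\times M).$$

We may therefore replace $F(Y^\varepsilon_t)$ by $(T_{0,t}F)(Y_0)$. Theorem 4(a), applied to $F-\mathsf m(F)$, finishes the proof. ∎

## 5. Fixed times

In Sections 5 and 6 the approximation is polygonal and $A_0=0$.

### 5.1 A reversible representation

We write fBm as a superposition of Ornstein–Uhlenbeck processes, a classical idea (compare [CC]). Let $O_t(a)\in\mathbb R^d$, for $t\in\mathbb R$ and $a\in L^2(0,\infty)$, be centred Gaussian with

$$\mathbb E\,O^i_s(a)O^j_t(b)=\delta_{ij}\int_0^\infty a(\lambda)b(\lambda)e^{-\lambda|t-s|}\,d\lambda .$$

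In an orthonormal basis, $O$ is a stationary reversible Markov process on $\mathbb R^{\mathbb N}$. Denote its marginal law by $\gamma$. We have $\int_0^\infty(1-e^{-\lambda t})\lambda^{-2H-1}d\lambda=c\,t^{2H}$. Hence, for a suitable $c'$, we may take

$$B_t-B_s=\lim_{r\downarrow0}\,(O_t-O_s)\big(c'\lambda^{-H-1/2}\mathbf 1_{\lambda>r}\big)\quad\text{in }L^2.$$

This is an antisymmetric function of $(O_s,O_t)$. Therefore

$$Q\Psi(O_0)=\mathbb E\big[e^{B_\varepsilon\cdot A}\Psi(O_\varepsilon)\mid O_0\big]$$

defines a self-adjoint contraction on $L^2(\gamma;\mathcal H)$. By the Markov property,

$$Q^k\Psi(O_0)=\mathbb E\big[T_{0,k\varepsilon}\Psi(O_{k\varepsilon})\mid O_0\big].$$

**Lemma 8.** *If $\Psi\in L^2(\gamma;\mathcal K^\perp)$ and $k_\varepsilon\varepsilon\to t>0$, then $\|Q^{k_\varepsilon}\Psi\|\to0$.*

*Proof.* By linearity and density we may take $\Psi=gf$, with $g$ a bounded scalar function and $f\in\mathcal D_m$. Put

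$$c_\varepsilon(s)=\mathbb E\big[g(O_0)g(O_s)\langle f,T_{0,s}f\rangle\big].$$

Then $c_\varepsilon(2k\varepsilon)=\|Q^k\Psi\|^2$ is nonincreasing in $k$. The map $s\mapsto g(O_s)$ is uniformly continuous in $L^2$. Also $\|T_{s,s'}f-f\|_{L^2}\le C\varepsilon^H$ for $0\le s'-s\le2\varepsilon$. With $S=\min(1,t/2)$ it follows that

$$S\|Q^{k_\varepsilon}\Psi\|^2\le\int_0^Sc_\varepsilon(s)\,ds+o(1).$$

Approximate $s\mapsto g(O_s)$ by a step function. Theorem 4(a) then shows that the integral tends to $0$. ∎

### 5.2 Proof of Theorem 3

For each $f\in\mathcal H$, density gives $\|T_{s,s'}f-f\|_{L^2}\to0$ uniformly over $0\le s'-s\le\varepsilon$. So we may replace each $t_j$ by a nearest point $s_j\in\varepsilon\mathbb Z$. Put $s_0=0$.

(a) Take $\psi,f$ as in the proof of Theorem 1(a). Lemma 8 gives $\mathbb E\langle\psi,T_{0,s_1}f\rangle\to0$.

(b) It suffices to find the limit of

$$\mathbb E\Big[f_0(Y_0)\prod_{j=1}^nF_j(B_{s_j}-B_{s_{j-1}})\,f_j(Y^\varepsilon_{s_j})\Big]\tag{13}$$

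for bounded continuous $F_j$ and $f_j$. We use (12) only on the functions $Pf_j$. It is trivial when these are constant.

For $j\geq1$, expand $f_j=Pf_j+(1-P)f_j$. By (12), the term containing only the $Pf_j$ converges to the claimed limit. In any other term, let $k$ be the last index at which $(1-P)f_k$ occurs. The later factors equal $\Xi_\varepsilon(Y^\varepsilon_{s_k})$, where

$$\Xi_\varepsilon=\prod_{j>k}F_j(B_{s_j}-B_{s_{j-1}})\,e^{(B_{s_j}-B_{s_k})\cdot A}Pf_j$$

is a bounded random element of $\mathcal K$. Define

$$\Psi_\varepsilon(O_{s_k})=\big((1-P)f_k\big)\,\mathbb E[\Xi_\varepsilon\mid O_{s_k}].$$

Since $P$ is a conditional expectation, $\Psi_\varepsilon\in L^2(\gamma;\mathcal K^\perp)$. By stationarity, $\Psi_\varepsilon$ converges in this space as $\varepsilon\to0$.

Fix a small $\delta>0$, and let $u\in\varepsilon\mathbb Z$ be nearest to $t_k-\delta$. Replace $B_{s_k}$ by $B_u$ in the factor $F_k$. The error tends to $0$ as $\varepsilon\to0$ and then $\delta\to0$.

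Now condition on $Y_0$ and $(O_s)_{s\le u}$. The pair $(O_u,Y_u^\varepsilon)$ has law $\gamma\otimes\mathsf m$, because the flow preserves $\mathsf m$. So the modified term is at most $C\|Q^{(s_k-u)/\varepsilon}\Psi_\varepsilon\|$ in absolute value. This tends to $0$ by Lemma 8.

(c) Let $\pi:M\to\Sigma$ be the orthonormal frame bundle, and let $V_1,\dots,V_d$ be its standard horizontal fields. They preserve the uniform measure $\mathsf m$, and the development is $\pi(Y^\varepsilon)$. By the computation of (13), it suffices to show that $P(F\circ\pi)$ is constant for every continuous $F$ on $\Sigma$.

The action of the orthogonal group on frames preserves $\mathsf m$ and $\mathfrak g'$, so it commutes with $P$. Thus $P(F\circ\pi)=\bar F\circ\pi$ for some $\bar F$. This function is annihilated by $\mathfrak g'$ and by all vertical fields.

By the structure equations, at a frame $(v_1,\dots,v_d)$ the field $[[V_i,V_j],V_k]$ projects to $\pm\mathrm{Riem}(v_i,v_j)v_k$. These vectors span the tangent space of $\Sigma$, since a vector orthogonal to all of them lies in the kernel of the Ricci tensor. Hence all derivatives of $\bar F\circ\pi$ vanish, and $\bar F$ is constant. ∎

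## 6. Sharpness: proof of Theorem 4(b)

We construct $\Psi\in L^2(\gamma;\mathcal H)$ such that

$$\|\Psi-f\|_{L^2}\le C\tau_m^H,\qquad\big\|e^{B_\varepsilon\cdot A}\Psi(O_\varepsilon)-\Psi(O_0)\big\|_{L^2}\le C\sqrt{\varepsilon/\tau_m}.\tag{14}$$

This suffices. Indeed $1-z^k\le k(1-z)$ on $[-1,1]$, so the spectral theorem gives, as in [Ba],

$$\mathbb E\|T_{0,k\varepsilon}\Psi(O_{k\varepsilon})-\Psi(O_0)\|^2=2\langle\Psi,(1-Q^k)\Psi\rangle\le2k\langle\Psi,(1-Q)\Psi\rangle\le Ck\varepsilon/\tau_m .$$

Replacing $\Psi$ by $f$, and rounding $t$ to the grid, costs $O(\tau_m^H)$ in $L^2$.

**Linear algebra.** Let $P_j$ be the projection onto $K_j=\mathcal D_{j-1}^\perp$. Thus $P_0=1$ and $f\in K_m$. Skew-symmetry gives

$$A_iK_{j+1}\subset K_j,\qquad [A_i,A_{i'}]K_1=0.$$

Put $A_i^{(j)}=P_jA_iP_j$, and define the norm

$$|v|_*=\tau_m^{-1/2}\|v\|+\sum_{0\le j<m}\tau_j^{-1/2}\|(1-P_{j+1})v\| .$$

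Then $\|(1-P_{j+1})v\|\le\tau_j^{1/2}|v|_*$ for every $j\ge0$. The operator $A_i-A_i^{(j)}$ vanishes on $K_{j+1}$, and $[A_i,A_{i'}^{(j)}]$ vanishes on $K_{j+2}$. Hence

$$\begin{aligned}
\|(A_i-A_i^{(j)})v\|&\le C\tau_j^{1/2}|v|_*,\\
\|[A_i,A_{i'}^{(j)}]v\|&\le C\tau_{j+1}^{1/2}|v|_*,\\
\|[A_i,A_{i'}^{(0)}]v\|&\le C\tau_0^{1/2}|v|_* .
\end{aligned}\tag{15}$$

The operator $(1-P_{l+1})A_i^{(j)}$ is zero if $l<j$, and it vanishes on $K_{l+2}$ if $l\ge j$. Since $(\tau_{l+1}/\tau_l)^{1/2}=\tau_l^{-H}$, it follows that

$$|A_i^{(j)}v|_*\le C\tau_j^{-H}|v|_* .\tag{16}$$

**The test function.** Put $\ell_k=2^k\varepsilon$ for $0\le k\le k_*$, where $k_*$ is maximal with $\ell_{k_*}\le\tau_m$. Let $j(k)$ be the least $j$ with $\ell_k\le\tau_j$. Put $I_0=[1/\varepsilon,\infty)$ and $I_k=[1/\ell_k,2/\ell_k)$ for $k\ge1$. Define

$$b_t^k=O_t\big(c'\lambda^{-H-1/2}\mathbf 1_{I_k}\big),\qquad\Delta^k=b_\varepsilon^k-b_0^k,\qquad\Delta^{\rm low}=B_\varepsilon-\sum_k\Delta^k .$$

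The covariance formula gives, for every $p<\infty$,

$$\|b_t^k\|_{L^p}\le C\ell_k^H,\qquad\|\Delta^k\|_{L^p}\le C\sqrt\varepsilon\,\ell_k^{H-1/2},\qquad\|\Delta^{\rm low}\|_{L^p}\le C\sqrt\varepsilon\,\tau_m^{H-1/2}.\tag{17}$$

For $b=(b^k)_k$ set $Z_k=-b^k\cdot A^{(j(k))}$ and

$$U(b)=e^{Z_0}e^{Z_1}\cdots e^{Z_{k_*}},\qquad\Psi(O_t)=U(b_t)f .$$

Each factor is orthogonal, so the first bound in (14) follows from (17).

For the second bound, let $b=b_0+r\Delta$ with $r\in[0,1]$. Call $e^{uZ_k}e^{Z_{k+1}}\cdots e^{Z_{k_*}}f$, for $u\in[0,1]$, a *tail vector*. By (16), every tail vector $v$ satisfies

$$|v|_*\le\Theta\,\tau_m^{-1/2}\|f\|,\qquad\Theta=\exp\Big(C\sum_k(|b_0^k|+|b^k_\varepsilon|)\,\tau_{j(k)}^{-H}\Big).$$

We have $\sum_k(\ell_k/\tau_{j(k)})^H\le C$. So the exponent is uniformly sub-Gaussian, and every moment of $\Theta$ is bounded uniformly in $\varepsilon$.

The $r$-derivative of $e^{rB_\varepsilon\cdot A}U(b)f$ has the same norm as

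$$(\Delta^{\rm low}\cdot A)\,Uf+\sum_{k,i}\Delta_i^k\,\big(A_iU+\partial_{b^k_i}U\big)f .\tag{18}$$

The first term is $O(\sqrt{\varepsilon/\tau_m})$ in $L^2$. For the others, Duhamel's formula gives

$$\big(A_iU+\partial_{b_i^k}U\big)f=\int_0^1\Big([A_i,U']v+U'\big(A_i-A_i^{(j(k))}\big)v\Big)\,du,$$

where $U'=e^{Z_0}\cdots e^{Z_{k-1}}e^{(1-u)Z_k}$ and $v$ is the complementary tail vector. Expanding $[A_i,U']$ by Duhamel's formula once more,

$$\|[A_i,U']v\|\le\sum_{k'\le k}\ \sup_{v'\text{ tail}}\|[A_i,Z_{k'}]v'\| .$$

Let $w_k=\tau_0^{1/2}$ if $j(k)=0$, and $w_k=\tau_{j(k)+1}^{1/2}$ otherwise. Recall that $A_i^{(0)}=A_i$. By (15), (17) and Hölder's inequality, the sum in (18) has $L^2$ norm at most

$$C\sqrt{\varepsilon/\tau_m}\,\Big(\sum_{k:\,j(k)\ge1}\ell_k^{H-1/2}\tau_{j(k)}^{1/2}+\sum_{k'\le k}\ell_k^{H-1/2}\ell_{k'}^Hw_{k'}\Big).$$

The first sum is at most $C\sum_{j=1}^m\tau_{j-1}^{H-1/2}\tau_j^{1/2}=Cm$. Since $H<1/4$, the second is at most

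$$C\sum_{k'}\ell_{k'}^{2H-1/2}w_{k'}\le C\Big(\varepsilon^{2H-1/2}\tau_0^{1/2}+\sum_{j=1}^m\tau_{j-1}^{2H-1/2}\tau_{j+1}^{1/2}\Big)=C\Big(1+\sum_{j=1}^m\tau_{j-1}^{2H^2}\Big).$$

Both sums are bounded. Integrating over $r$ proves (14), and hence the estimate in Theorem 4(b).

Finally, take $S=c\tau_m$ with $c$ small. For small $\varepsilon$ the estimate gives $\|\int_0^ST_{0,t}f\,dt\|_{L^2}\ge S\|f\|/2$. This matches (4) up to a constant. ∎
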